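\documentclass[11pt, a4paper]{article}
\usepackage{amsmath, amssymb, amsthm, paralist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
{\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}}

\newcommand{\GO}{\mathsf{GO}}
\newcommand{\PGO}{\mathsf{PGO}}
\newcommand{\Or}{\mathsf{O}}
\newcommand{\Spin}{\mathsf{Spin}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Sn}{Sn}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\Sim}{Sim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\numberwithin{equation}{section}

\begin{document}

\title{The norm principle for spinor groups\\ and Serre's question on torsors}
\author{Claude}
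\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the norm principle for the groups of type $\mathsf D_n$ arising from quadratic forms, in every characteristic, by descending a maximal torus along a suitable involution. In characteristic not $2$, it follows that a torsor under such a reductive group has a rational point as soon as it has a zero-cycle of degree one. For smooth connected linear algebraic groups in general, we show that this implication fails, by means of a unipotent group over $\F_2(t)$.
\end{abstract}

\section{Introduction}

The norm principle goes back to two theorems about a quadratic form $q$ over a field $k$ and a finite extension $E/k$. The norm $\N_{E/k}$ carries similarity factors of $q_E$ to similarity factors of $q$ (Scharlau), and it carries spinor norms to spinor norms (Knebusch). P.~Gille \cite{Gi} and A.~Merkurjev \cite{Me} placed both theorems in the setting of algebraic groups. A connected reductive $k$-group $G$ is said to satisfy the {\em norm principle} if
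\[ \N_{E/k}\bigl(f(G(E))\bigr) \subseteq f(G(k)) \]
for every homomorphism $f$ from $G$ to a commutative algebraic group and every finite separable extension $E/k$.

In this paper, we prove the norm principle for the spinor groups of quadratic forms, that is, for all reductive groups whose adjoint group is $\PGO^+(q)$. It contains the theorems of Scharlau and Knebusch for these extensions, but it is not a formal consequence of them: the multiplier of a similitude and its spinorial part have to be controlled together.

P.~Barquero and A.~Merkurjev \cite{BM} established the norm principle for groups without factors of type $\mathsf D_n$ ($n \ge 4$), $\mathsf E_6$ or $\mathsf E_7$. For type $\mathsf D_n$, N.~Bhaskhar \cite{Bh} isolated a scalar obstruction. She then showed with V.~Chernousov and A.~Merkurjev \cite{BCM} that the problem for quadratic forms over a complete discretely valued field, of residue characteristic not $2$, reduces to the same problem over the finite extensions of the residue field. As far as we know, the case of an arbitrary field has remained open. The method of Gille and Merkurjev applies only to $R$-trivial elements, and $\PGO^+(q)$ can fail to be $R$-trivial already for forms of dimension $8$ and trivial discriminant \cite{Gi2, AB}.

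Our approach is instead a Galois descent, which resembles the construction of the Moufang sets of mixed type $\mathsf F_4$ by E.~Callens and T.~De Medts \cite{CD}. There, a group over a quadratic extension is brought down to the ground field by a map $x \mapsto M^{-1}\overline{x}M$, where $M$ is an orthogonal involution inverting a maximal torus. Here, a similitude $g$ with scalar square plays a role similar to that of $M$. Conjugation by $g$ and the Galois involution then both invert $g\overline{g}$, up to a scalar. So the maximal torus determined by $g\overline{g}$ descends to $k$, and on a torus the norm principle is obvious.

One reason for the interest in the norm principle is a question of J.-P.~Serre \cite{Se}: does a torsor under a connected linear algebraic group have a rational point whenever it has a zero-cycle of degree one? B.~Totaro \cite{To} asks this for all smooth connected linear algebraic groups over all fields. The answer is positive over number fields \cite{Sa}, and in characteristic not $2$ it is positive for the simply connected and adjoint classical groups \cite{BL, Bl} and for reductive groups with factors of type $\mathsf A$, $\mathsf B$, $\mathsf C$ only \cite{Bh}. We add the factors of type $\mathsf D$ that come from quadratic forms. We also prove that a positive answer for all reductive groups would imply the norm principle for all of them. Finally, we show that the answer is negative in Totaro's generality. Our example is unipotent, so it does not decide the reductive case.

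Section~\ref{se:setup} collects what we need about norms and quadratic forms. In section~\ref{se:torus} we construct the torus, and in section~\ref{se:np} we derive our main result (Theorem~\ref{th:main}). Section~\ref{se:serre} treats Serre's question for reductive groups (Theorems~\ref{th:serre} and~\ref{th:converse}), and section~\ref{se:example} contains the counterexample (Theorem~\ref{th:example}).

\section{Setup}\label{se:setup}

\subsection{The norm principle in terms of cohomology}

All cohomology is flat cohomology, written additively when the coefficients are commutative. Reductive groups are connected.

Let $G_{\ad}$ be an adjoint semisimple $k$-group, with simply connected cover $\tilde G$, and let $\mu$ be the center of $\tilde G$. For each extension $E/k$ we have a connecting homomorphism $\delta \colon G_{\ad}(E) \to H^1(E,\mu)$. We put
\[ \Delta(E) := \delta\bigl(G_{\ad}(E)\bigr) = \ker\bigl(H^1(E,\mu) \to H^1(E,\tilde G)\bigr). \]
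This is a subgroup of $H^1(E,\mu)$. The following reformulation is standard; compare \cite{BM, BCM}.

\begin{lemma}\label{le:equiv}
The norm principle holds for all reductive $k$-groups with adjoint group $G_{\ad}$ if and only if
\begin{equation}\label{eq:np}
\cor_{E/k} \Delta(E) \subseteq \Delta(k)
\end{equation}
for all finite separable extensions $E/k$.
\end{lemma}
\begin{proof}
Let $G$ be such a group, with center $Z$ and derived group $G'$. Put $C := G/G'$ and $\mu' := Z \cap G'$, and let $\pi \colon \mu \to \mu'$ be the natural map. Every homomorphism from $G$ to a commutative group factors through $f \colon G \to C$. Let $\partial \colon C(E) \to H^1(E,\mu')$ be the connecting map of $1 \to \mu' \to Z \to C \to 1$. The connecting map of the central extension $1 \to \mu' \to G \to G_{\ad} \times C \to 1$ sends $(g,c)$ to $\pi_*\delta(g) + \partial(c)$. Hence
\begin{equation}\label{eq:image}
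f(G(E)) = \{ c \in C(E) \mid \partial(c) \in \pi_*\Delta(E) \}.
\end{equation}
Since $\partial \circ \N_{E/k} = \cor_{E/k} \circ\, \partial$, condition \eqref{eq:np} implies the norm principle for $G$.

Conversely, embed $\mu$ in a quasi-trivial torus $S$ and take $G = (\tilde G \times S)/\mu$. Then $\mu' = \mu$ and $Z = S$, so $\partial$ is surjective by Hilbert's Theorem~90. Now \eqref{eq:np} follows from \eqref{eq:image} and the norm principle for $G$.
\end{proof}

An element $g \in G(E)$ is {\em $R$-trivial} if there is a rational map $\A^1_E \dashrightarrow G_E$ that is defined at $0$ and $1$ and takes the values $1$ and $g$ there. We will use two known results.

\begin{theorem}\label{th:known}
Let $G$ be a reductive $k$-group.
\begin{compactenum}[\rm (i)]
\item {\rm (\cite{BM})} If the Dynkin diagram of $G$ has no component of type $\mathsf D_n$ $(n \ge 4)$, $\mathsf E_6$ or $\mathsf E_7$, then $G$ satisfies the norm principle.
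\item {\rm (\cite{Gi, Me})} Let $f$ be a homomorphism from $G$ to a torus, and let $E/k$ be finite and separable. If $g \in G(E)$ is $R$-trivial, then $\N_{E/k}(f(g)) \in f(G(k))$.
\end{compactenum}
\end{theorem}

\subsection{Quadratic forms}\label{ss:forms}

Our references are \cite{EKM} and \cite{KMRT}; the characteristic is arbitrary. Let $k$ be an infinite field, and let $q$ be a quadratic form on a $k$-vector space $V$ of dimension $2n$. We always assume that $q$ is {\em nonsingular}, i.e.\@ that its polar form $b$ is nondegenerate. We write $x \mapsto x^*$ for the adjoint involution of $b$ on $\End(V)$.

A {\em similitude} with {\em multiplier} $\lambda$ is an invertible linear map $g$ with $q(gv) = \lambda q(v)$ for all $v$. It satisfies $g^* = \lambda g^{-1}$. The multipliers form a group $\Sim(q) \le k^\times$. We write $\GO^+(q)$ and $\Or^+(q)$ for the identity components of the groups of similitudes and of isometries, and $\PGO^+(q)$ for the quotient of $\GO^+(q)$ by the scalars. Reflections lie outside $\Or^+(q)$, so every element of $\Sim(q)$ is the multiplier of an element of $\GO^+(q)(k)$. Let $\sn \colon \Or^+(q)(k) \to k^\times/k^{\times 2}$ be the spinor norm, and let $\Sn(q) \le k^\times$ be the preimage of its image.

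We need the following classical facts.
\begin{compactenum}[(Q1)]
\item Witt cancellation holds for nonsingular forms.
\item (Springer) Two nonsingular forms that become isometric over an extension of odd degree are isometric.
\item (Knebusch) For every finite extension $E/k$, we have $\N_{E/k}(\Sn(q_E)) \subseteq \Sn(q)$.
\item The $k$-points of a reductive $k$-group are Zariski dense.
\end{compactenum}
For (Q1)--(Q3), see \cite[\S 8 and \S 18]{EKM}. To read (Q3) off from the statement given there, scale $q$ so that it represents $1$; then $\Sn(q)$ is the group generated by the nonzero values of $q$. For (Q4), see \cite[18.3]{Bo}.

Now assume $n \ge 2$, and take $G_{\ad} = \PGO^+(q)$ and $\tilde G = \Spin(q)$. The isogenies $\Spin(q) \to \Or^+(q) \to \PGO^+(q)$ give an exact sequence $1 \to \mu_2 \to \mu \to \mu_2 \to 1$, and hence an exact sequence
\begin{equation}\label{eq:seq}
\mu_2(E) \longrightarrow E^\times/E^{\times 2} \overset{i}{\longrightarrow} H^1(E,\mu) \overset{p}{\longrightarrow} E^\times/E^{\times 2}.
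\end{equation}
The first map is the restriction of the spinor norm to the scalars $\pm 1$. By Hilbert's Theorem~90, every element of $\PGO^+(q)(E)$ lifts to some $\gamma \in \GO^+(q)(E)$, and we denote its image under $\delta$ by $\delta(\gamma)$. Then $p(\delta(\gamma))$ is the class of the multiplier of $\gamma$, and
\begin{equation}\label{eq:sn}
\delta(s) = i(\sn(s)) \quad \text{for all } s \in \Or^+(q)(E).
\end{equation}

\begin{lemma}\label{le:spinor}
Let $\alpha \in E^\times$. Then $i(\alpha) \in \Delta(E)$ if and only if $\alpha \in \Sn(q_E)$.
\end{lemma}
\begin{proof}
One implication is \eqref{eq:sn}. Suppose that $i(\alpha) = \delta(\gamma)$. The multiplier of $\gamma$ is a square because $p \circ i$ is trivial, so after scaling we may assume that $\gamma \in \Or^+(q)(E)$. Then $i(\alpha) = i(\sn(\gamma))$, and the kernel of $i$ consists of spinor norms by \eqref{eq:seq}.
\end{proof}

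\section{Construction of a torus from an involution}\label{se:torus}

In this section, $k$ is infinite and $E/k$ is a separable quadratic extension. We denote the Galois involution by $x \mapsto \overline{x}$, also on $V_E$ and on $\End(V_E)$. We fix $\lambda \in \Sim(q_E)$. Our goal is to realize $\lambda$ inside a torus that is defined over $k$.

\subsection{A similitude with scalar square}

In characteristic not $2$, the following decomposition is due to Elman and Lam \cite{EL}. We include a proof that works in all characteristics.

\begin{lemma}\label{le:planes}
The space $V_E$ is an orthogonal sum of nonsingular planes, each of which has $\lambda$ as a multiplier.
\end{lemma}
\begin{proof}
Choose $v \in V_E$ with $a := q(v) \neq 0$. The affine quadric $Y$ defined by $q(w) = \lambda a$ has an $E$-point, since $\lambda$ is a multiplier. It is homogeneous under $\Or^+(q)$, so $Y(E)$ is dense in $Y$ by (Q4).

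The function $w \mapsto b(v,w)$ is not constant on $Y$. Indeed, over an algebraic closure we can write $v = e + af$ for a hyperbolic pair $(e,f)$, and at the points $w = se + \lambda a s^{-1} f$ the function takes the values $as + \lambda a s^{-1}$. So there is a $w \in Y(E)$ with $b(v,w)^2 \neq 4q(v)q(w)$. Then $v$ and $w$ span a nonsingular plane $P$.

Since $P$ represents $a$, it is isometric to $a\N_{K/E}$ for a quadratic \'etale $E$-algebra $K$. Since it also represents $\lambda a$, the element $\lambda$ is a norm from $K$, and hence a multiplier of $P$. By (Q1), $\lambda$ is a multiplier of $P^\perp$, and we conclude by induction.
\end{proof}

On a plane $(K, a\N_{K/E})$ as in this proof, choose $z \in K$ of norm $\lambda$ and consider the map $x \mapsto z\,\iota(x)$, where $\iota$ is the standard involution of $K$. It is a similitude with multiplier $\lambda$, its square is $\lambda$, and over an algebraic closure it interchanges the two isotropic lines. The orthogonal sum of these maps is a similitude $g_0$ of $q_E$ with multiplier $\lambda$ and with $g_0^2 = \lambda$.

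\subsection{General position}

We call a similitude with multiplier $\nu$ {\em regular} if it has $2n$ distinct eigenvalues, none of which has square $\nu$. This is an open condition, and it is invariant under multiplication by scalars.

\begin{lemma}\label{le:generic}
There is a similitude $g$ of $q_E$ with multiplier $\lambda$ such that $g^2 = \lambda$ and $g\overline{g}$ is regular.
\end{lemma}
\begin{proof}
We look for $g$ of the form $hg_0h^{-1}$ with $h \in \Or^+(q)(E)$. By (Q4), applied to the Weil restriction $R_{E/k}\Or^+(q)$, the pairs $(h,\overline{h})$ are dense in $\Or^+(q) \times \Or^+(q)$. It is therefore enough to find points $h_1, h_2$ of $\Or^+(q)$ over an algebraic closure such that
\[ (h_1 g_0 h_1^{-1})(h_2 \overline{g_0} h_2^{-1}) \]
is regular.

Fix a hyperbolic basis $(e_i,f_i)_{1 \le i \le n}$ over the algebraic closure, and let $r$ be the isometry interchanging $e_i$ and $f_i$ for all $i$. By construction, $g_0$ and $\overline{g_0}$ are scalar multiples of isometries conjugate to $r$. These conjugacies can be realized in $\Or^+(q)$, because $r$ commutes with the reflection interchanging $e_1$ and $f_1$. So it suffices to find $d \in \Or^+(q)$ such that $r \cdot drd^{-1}$ is regular. Let $d$ multiply $e_i$ by $d_i$ and $f_i$ by $d_i^{-1}$. Then $rdrd^{-1} = d^{-2}$, which is regular for a general choice of the $d_i$.
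\end{proof}

\subsection{Descent of the torus}

\begin{proposition}\label{pr:torus}
For every $\lambda \in \Sim(q_E)$, there are a maximal torus $T$ of $\GO^+(q)$, defined over $k$, and an element $t \in T(E)$ with multiplier $\lambda$.
\end{proposition}
\begin{proof}
Let $g$ be as in Lemma~\ref{le:generic}, and put $u := g\overline{g}$. This is a similitude with multiplier $\nu := \lambda\overline{\lambda} \in k^\times$. From $g^2 = \lambda$ and $\overline{g}^{\,2} = \overline{\lambda}$, we get
\begin{equation}\label{eq:key}
\overline{u} \;=\; \overline{g}g \;=\; \nu u^{-1} \;=\; u^* \qquad \text{and} \qquad gug^{-1} \;=\; \overline{g}g \;=\; u^*.
\end{equation}
As $u$ is regular, $E[u]$ is an \'etale subalgebra of $\End(V_E)$ of dimension $2n$. By \eqref{eq:key}, it is stable under the Galois involution and under $*$. Hence $E[u] = L \otimes_k E$ for a $*$-stable \'etale subalgebra $L$ of $\End(V)$ of dimension $2n$. The second half of \eqref{eq:key} shows that
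\begin{equation}\label{eq:conj}
gxg^{-1} = x^* \quad \text{for all } x \in L \otimes_k E.
\end{equation}

We now describe $L$ over a separable closure. If $v$ and $w$ are eigenvectors of $u$ with eigenvalues $\xi$ and $\eta$, then
\[ (\xi^2 - \nu)\,q(v) = 0 \quad \text{and} \quad (\xi\eta - \nu)\,b(v,w) = 0. \]
By regularity, $u$ is therefore diagonal in a hyperbolic basis $(e_i,f_i)$. In this basis, $L$ becomes the algebra of all diagonal matrices, $*$ interchanges the entries at $e_i$ and $f_i$, and
\[ q\Bigl(\sum_i (x_ie_i + y_if_i)\Bigr) = \sum_i x_iy_i. \]
Two things follow. First, the invertible elements $x$ of $L$ for which $x^*x$ is a scalar form a maximal $k$-torus $T$ of $\GO^+(q)$. Second,
\begin{equation}\label{eq:sym}
q(xv) = q(x^*v) \quad \text{for all } x \in L \otimes_k E \text{ and } v \in V_E.
\end{equation}

The $L$-module $V$ is faithful and $\dim V = \dim L$, so it is free of rank one. Let $v_0$ be a generator, and write $gv_0 = tv_0$ with $t \in L \otimes_k E$. By \eqref{eq:conj}, we have $g(xv_0) = tx^*v_0$ for all $x \in L \otimes_k E$. Using \eqref{eq:sym}, we find
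\[ q(t\,x^*v_0) = \lambda\, q(xv_0) = \lambda\, q(x^*v_0). \]
Every vector of $V_E$ has the form $x^*v_0$, so $t$ is a similitude with multiplier $\lambda$. In particular $t^*t = \lambda$, and $t \in T(E)$.
\end{proof}

\section{The norm principle for spinor groups}\label{se:np}

We keep the notation of section~\ref{ss:forms}, with $n \ge 2$. As in \cite{BCM}, we treat quadratic extensions and extensions of odd degree separately.

\subsection{Quadratic extensions}

\begin{lemma}\label{le:quad}
If $E/k$ is a separable quadratic extension, then $\cor_{E/k}\Delta(E) \subseteq \Delta(k)$.
\end{lemma}
\begin{proof}
Let $\gamma \in \GO^+(q)(E)$. By Proposition~\ref{pr:torus}, there are a maximal $k$-torus $T$ and an element $t \in T(E)$ with the same multiplier as $\gamma$. Then $s := t^{-1}\gamma$ lies in $\Or^+(q)(E)$, and
\[ \delta(\gamma) = \delta(t) + i(\sn(s)). \]
The preimage in $\Spin(q)$ of the image of $T$ in $\PGO^+(q)$ is a $k$-torus. So the restriction of $\delta$ to $T$ comes from an exact sequence of commutative $k$-groups, and
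\[ \cor_{E/k}\delta(t) = \delta\bigl(\N_{E/k}(t)\bigr) \in \Delta(k). \]
Moreover, $\cor_{E/k}\, i(\sn(s)) = i\bigl(\N_{E/k}(\sn(s))\bigr)$ lies in $\Delta(k)$ by (Q3) and Lemma~\ref{le:spinor}.
\end{proof}

\subsection{Extensions of odd degree}

\begin{lemma}\label{le:odd}
Let $k'/k$ be an extension of odd degree, and let $\eta \in H^1(k,\mu)$. If $\eta_{k'} \in \Delta(k')$, then $\eta \in \Delta(k)$.
\end{lemma}
\begin{proof}
Let $\lambda \in k^\times$ represent $p(\eta)$. Then $\lambda \in \Sim(q_{k'})$, so $\lambda \in \Sim(q)$ by (Q2). Choose $\gamma \in \GO^+(q)(k)$ with multiplier $\lambda$. By \eqref{eq:seq}, we have $\eta - \delta(\gamma) = i(\alpha)$ for some $\alpha \in k^\times$. Lemma~\ref{le:spinor} gives $\alpha \in \Sn(q_{k'})$, and (Q3) gives $\alpha^{[k':k]} \in \Sn(q)$. The degree is odd and $\Sn(q)$ contains the squares, so $\alpha \in \Sn(q)$. Hence $\eta \in \Delta(k)$.
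\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{th:main}
Let $k$ be an arbitrary field.
\begin{compactenum}[\rm (i)]
\item Let $q$ be a nonsingular quadratic form of even dimension at least $4$ over $k$, and let $\mu$ be the center of $\Spin(q)$. For every finite separable extension $E/k$, the corestriction maps
\[ \ker\bigl(H^1(E,\mu) \to H^1(E,\Spin(q))\bigr) \quad \text{into} \quad \ker\bigl(H^1(k,\mu) \to H^1(k,\Spin(q))\bigr). \]
\item Let $G$ be a reductive $k$-group, and write $G_{\ad} = \prod_j R_{l_j/k}(G_j)$ with each $G_j$ absolutely simple. Assume that no $G_j$ is of type $\mathsf E_6$ or $\mathsf E_7$, and that each $G_j$ of type $\mathsf D_n$, $n \ge 4$, is isomorphic to $\PGO^+(q_j)$ for a quadratic form $q_j$ over $l_j$. Then $G$ satisfies the norm principle.
\end{compactenum}
\end{theorem}
\begin{proof}
(i) If $k$ is finite, then $H^1(k,\Spin(q))$ is trivial by Lang's theorem, and there is nothing to prove. Assume that $k$ is infinite. Let $M$ be a Galois closure of $E/k$, and let $k'$ be the fixed field of a Sylow $2$-subgroup of $\operatorname{Gal}(M/k)$. Then $[k':k]$ is odd, and $E \otimes_k k' = \prod_i E_i$, where each $E_i$ is obtained from $k'$ by a tower of separable quadratic extensions. For $\eta \in \Delta(E)$, we have
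\[ (\cor_{E/k}\eta)_{k'} = \sum_i \cor_{E_i/k'}(\eta_{E_i}). \]
The right-hand side lies in $\Delta(k')$, by Lemma~\ref{le:quad} applied to each step of each tower. Lemma~\ref{le:odd} now gives $\cor_{E/k}\eta \in \Delta(k)$.

(ii) The group $\Delta(E)$ for $G_{\ad}$ is the product of the groups $\Delta(l_j \otimes_k E)$ for the $G_j$, compatibly with corestriction. So \eqref{eq:np} can be checked for each $G_j$ over $l_j$. It holds by (i) for the factors $\PGO^+(q_j)$, and by Theorem~\ref{th:known}(i) and Lemma~\ref{le:equiv} for the others. We conclude by Lemma~\ref{le:equiv}.
\end{proof}

\begin{remark}
We used that the quadratic pair defining $G_j$ lives on a split algebra, both to obtain $g_0$ and to choose the generator $v_0$. We make no claim about the other groups of type $\mathsf D_n$.
\end{remark}

\section{Serre's question for reductive groups}\label{se:serre}

The passage from the norm principle to Serre's question is due to Bhaskhar \cite{Bh}. We give the short argument in our notation.

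\begin{theorem}\label{th:serre}
Let $k$ be a field of characteristic not $2$, and let $G$ be a reductive $k$-group with $G_{\ad} = \prod_j R_{l_j/k}(G_j)$. Assume that each $G_j$ is of type $\mathsf A$, $\mathsf B$ or $\mathsf C$, or is isomorphic to $\PGO^+(q_j)$ for a quadratic form $q_j$ over $l_j$. Then every $G$-torsor with a zero-cycle of degree one has a $k$-point.
\end{theorem}
\begin{proof}
Let $\xi \in H^1(k,G)$ be the class of such a torsor. The index of a smooth variety can be computed from its closed points with separable residue field \cite[Theorem~9.2]{GLL}. So $\xi$ becomes trivial over finite separable extensions $E_i/k$ whose degrees have greatest common divisor $1$.

By the main theorem of \cite{Bl}, the assertion holds for adjoint semisimple groups with classical factors in characteristic not $2$. Hence $\xi$ has trivial image in $H^1(k,G_{\ad})$, and so it comes from some $z \in H^1(k,Z)$, where $Z$ is the center of $G$.

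Let $j \colon \mu \to Z$ be the natural map. For every extension $E/k$, the kernel of $H^1(E,Z) \to H^1(E,G)$ is $j_*\Delta(E)$. Thus $z_{E_i} \in j_*\Delta(E_i)$. Since \eqref{eq:np} holds for $G_{\ad}$ by Theorem~\ref{th:main}, we get
\[ [E_i:k]\, z = \cor_{E_i/k}(z_{E_i}) \in j_*\Delta(k) \]
for all $i$. It follows that $z \in j_*\Delta(k)$, so $\xi$ is trivial.
\end{proof}

The next theorem shows that the norm principle cannot be bypassed in an approach to Serre's question.

\begin{theorem}\label{th:converse}
Suppose that the norm principle fails for a reductive group $H$ over a field $k$. Then there are a finitely generated extension $F/k$, a reductive $F$-group $G$, and a $G$-torsor that has a zero-cycle of degree one but no $F$-point.
\end{theorem}
\begin{proof}
Let $f \colon H \to C$ be the quotient by the derived group $H'$. By assumption, there are a finite separable extension $E/k$ and an element $h \in H(E)$ such that
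\[ \nu := \N_{E/k}(f(h)) \notin f(H(k)). \]
The field $k$ is infinite, by Lang's theorem. By \eqref{eq:image}, the group $C(k)/f(H(k))$ is killed by the order $m$ of the center of $H'$. Choose a finite separable extension $k_1/k$ and $h_1 \in H(k_1)$ with $f(h_1) = \nu$, and choose a prime $\ell$ not dividing $m\,[k_1:k]$.

Let $A := R_{E/k}(\Z/\ell\Z)$. This is a finite \'etale $k$-group of order $d := \ell^{[E:k]}$. Its points over a separable closure $k_s$ are the functions from $\Hom_k(E,k_s)$ to $\Z/\ell\Z$. The characteristic functions of single points form a Galois orbit, so $A$ has a connected component isomorphic to $\Spec E$.

Let $W$ be a faithful linear representation of $A$, and put $K := k(W)$ and $F := k(W/A)$. Then $\Spec K$ is an $A$-torsor over $F$. Hence $K/F$ is separable of degree $d$, and the $K$-algebra $K \otimes_F K \cong k[A] \otimes_k K$ has $E \otimes_k K$ as a direct factor. Consider the surjective homomorphism
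\[ \varphi := \N_{K/F} \circ f \colon R_{K/F}(H_K) \to C_F. \]
Its kernel $G$ is an extension of a torus by $R_{K/F}(H'_K)$, so it is reductive. The fiber $X := \varphi^{-1}(\nu^d)$ is a $G$-torsor.

The torsor $X$ has a point over $K$: take the element of $H(K \otimes_F K)$ that equals $h^d$ on the factor $E \otimes_k K$ and $1$ on the other factors. It also has a point over $F \otimes_k k_1$, namely $h_1$. The degrees $d$ and $[k_1:k]$ are coprime, so $X$ has a zero-cycle of degree one.

Suppose that $X(F) \neq \emptyset$, so that $\nu^d = \N_{K/F}(f(g))$ for some $g \in H(K)$. We view $g$ as a rational map $W \dashrightarrow H$, and let $g_0 \in H(k)$ be its value at some $w_0 \in W(k)$ where it is defined. Restricting $g$ to the line through $w_0$ and the generic point of $W$, we see that $g_0^{-1}g$ is $R$-trivial in $H(K)$. By Theorem~\ref{th:known}(ii),
\[ \nu^d = f(g_0)^d\, \N_{K/F}\bigl(f(g_0^{-1}g)\bigr) \in f(H(F)) \subseteq f(H(K)). \]
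Specializing at a general point of $W(k)$ gives $\nu^d \in f(H(k))$. Since $d$ is prime to $m$, we get $\nu \in f(H(k))$, a contradiction.
\end{proof}

\section{A counterexample in characteristic $2$}\label{se:example}

We end by showing that Serre's question has a negative answer for smooth connected groups in general. Let $k$ be a field of characteristic $2$ with a discrete valuation $v$ whose residue field does not contain $\F_4$, and let $t \in k$ with $v(t) = 1$. The fields $\F_2(t)$ and $\F_2(\!(t)\!)$ are examples.

Let $U \subset \A^4$ be the set of points $(x,y,b,c)$ with
\begin{equation}\label{eq:V}
x = tx^4 + t^2y^4.
\end{equation}
We define a multiplication on $U$ by
\[ (x,y,b,c)(x',y',b',c') := \bigl(x+x',\; y+y',\; b+b'+txx'^2,\; c+c'+txy'^2\bigr). \]
Equation \eqref{eq:V} is additive and the two correction terms are bi-additive, so $U$ is a unipotent algebraic group. Put
\[ \varphi(x,y,b,c) := b^2 + b + tc^2 + tx^3. \]

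\begin{lemma}\label{le:group}
The map $\varphi \colon U \to \mathbb G_a$ is a homomorphism. Its kernel $G$ is a smooth connected unipotent $k$-group of dimension $2$.
\end{lemma}
\begin{proof}
Let $B := txx'^2$ and $C := txy'^2$. Using \eqref{eq:V} for $(x',y')$, we get
\[ B^2 + B + tC^2 = tx^2(tx'^4 + t^2y'^4) + txx'^2 = tx^2x' + txx'^2. \]
The right-hand side equals $t(x+x')^3 + tx^3 + tx'^3$, so $\varphi$ is a homomorphism.

The group $G$ is an extension of the curve \eqref{eq:V} in the $(x,y)$-plane by the curve $b^2 + b = tc^2$ in the $(b,c)$-plane. Over an algebraic closure, the functions
\begin{equation}\label{eq:mixed}
t^{1/4}x + t^{1/2}y \qquad \text{and} \qquad b + t^{1/2}c
\end{equation}
identify these curves with $\mathbb G_a$, because $x$ is the fourth power of the first function and $b$ is the square of the second. So both curves are smooth and connected, and hence so is $G$.
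\end{proof}

\begin{theorem}\label{th:example}
The $G$-torsor $X := \varphi^{-1}(1)$ has points over separable extensions of $k$ of degrees $2$ and $3$, but it has no $k$-point.
\end{theorem}
\begin{proof}
Let $\omega^2 + \omega = 1$ and $\tau^3 = t$. Then $k(\omega)$ and $k(\tau)$ are separable extensions of degrees $2$ and $3$, and $(0,0,\omega,0)$ and $(\tau^{-1},0,0,0)$ are points of $X$.

Suppose that $(x,y,b,c) \in X(k)$. We claim that $v(x) \ge 0$, and we may assume that $x \neq 0$. The two terms on the right-hand side of \eqref{eq:V} have different valuations, so $v(x) \le v(tx^4) = 1 + 4v(x)$. This proves the claim, and hence $v(tx^3) > 0$. Now
\[ b^2 + b + 1 + tx^3 = tc^2. \]
If $v(b) \ge 0$, the left-hand side is a unit, since the residue field does not contain $\F_4$. If $v(b) < 0$, it has valuation $2v(b)$. In both cases it is nonzero of even valuation, whereas $tc^2$ is zero or has odd valuation. This is a contradiction.
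\end{proof}

\begin{remark}
The equations $y = c = 0$ define a finite subgroup of $G$. It is a twisted form of the quaternion group of order $8$, which is the analogue for $\F_4/\F_2$ of the root groups in \cite{CD}. For this finite group, the theorem reflects an example of Losey and Stonehewer \cite{LS} of complements that are locally conjugate but not conjugate. To obtain a connected group, we let the coordinates \eqref{eq:mixed} range over a purely inseparable extension, as is done for mixed groups. The last step of the proof is then the anisotropy of the mixed quadratic form $\N_{k(\omega)/k} \perp \langle t \rangle$. The group $G$ itself is a variant of Gabber's non-commutative wound unipotent group \cite[Appendix~B]{CGP}.
\end{remark}

\begin{remark}
It would be interesting to have such a torsor under a reductive group. By Theorem~\ref{th:converse}, one reductive group violating the norm principle would suffice. By Theorem~\ref{th:main}, that group would need a factor of type $\mathsf E_6$ or $\mathsf E_7$, or a factor of type $\mathsf D_n$ that does not come from a quadratic form.
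\end{remark}

\end{document}
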